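# The instanton formula for vacuum tunnelling in $P(\phi)_2$, and the kink mass in infinite volume

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the one-loop instanton formula, with its prefactor, for the splitting of the two vacua of a double-well $P(\phi)_2$ Hamiltonian on a circle. There is no ultraviolet cutoff, and the logarithmic error per unit length is small uniformly in the circumference. We also prove that in infinite volume the tunnelling rate, the surface tension and the antiperiodic kink mass exist, coincide, and obey the Dashen–Hasslacher–Neveu formula.

## 1. The result

### The model

Let $W\ge0$ be an even polynomial with zero set $\{\pm1\}$ and $W''(\pm1)=m^2>0$. Put
$$U(\phi)=\hbar^{-1}W(\sqrt\hbar\,\phi)-\tfrac12m^2\phi^2,\qquad \omega_p=\sqrt{p^2+m^2}.$$
On a circle of length $L$, with periodic $(+)$ or antiperiodic $(-)$ boundary conditions, let
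$$H_L^\pm=d\Gamma(\omega)+e^\pm(L)+\int_0^L:\!U(\phi(x))\!:dx,\qquad e^\pm(L)=\frac1{2\pi}\int_{\mathbb R}\log(1\mp e^{-L\omega_p})\,dp .$$
The constant $e^\pm(L)$ is the free Casimir energy.

Wick ordering refers to mass $m$ on the whole line, so the counterterms are the same for every $L$ and both boundary conditions. Explicitly, write $Q_b=e^{-b\partial^2/2}Q$ for a polynomial $Q$. The interaction is the limit of $\int U_b(\phi_N)\,dx$, where $\phi_N$ keeps the momenta $|p|\le N$ and
$$b=\frac1L\sum_{|p|\le N}\frac1{2\omega_p}-z_L^\pm,\qquad z_L^\pm=\frac1{2\pi}\sum_{j\neq0}(\pm1)^jK_0(m|j|L).\tag{1}$$

The operator $H_L^+$ commutes with the parity $P:\phi\mapsto-\phi$. Let $E_0(L)$ be its lowest even eigenvalue and $E_0(L)+\delta_L$ its lowest odd eigenvalue.

Let $k$ be the kink, defined by $k'=\sqrt{2W(k)}$ and $k(0)=0$. Put
$$\sigma=\int_{\mathbb R}k'^2,\qquad v=W''(k)-m^2,\qquad d(\lambda)=\det{}_2\bigl(1+v(-\partial^2+m^2+\lambda)^{-1}\bigr),$$
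where $\det_2$ is the Carleman determinant on $L^2(\mathbb R)$. Define
$$D_L=e^{Lz_L^+\int v}\;d'(0)\prod_{0\ne p\in\frac{2\pi}L\mathbb Z}d(p^2),\qquad 
\delta_L^{\rm sc}=\sqrt{\frac{2\sigma L}{\pi\hbar D_L}}\;e^{-\sigma L/\hbar},\qquad 
\mu=\frac1{4\pi}\int_{\mathbb R}\log d(p^2)\,dp .$$

**Theorem.** There are $\hbar_0,\gamma,c>0$, depending only on $W$, such that the following hold for $0<\hbar<\hbar_0$.

**(a)** For every $L\ge1$,
$$\bigl|\log(\delta_L/\delta_L^{\rm sc})\bigr|\le\hbar^\gamma L .$$
All eigenvalues of $H_L^+$ other than $E_0(L)$ and $E_0(L)+\delta_L$, counted with multiplicity, are at least $E_0(L)+c$.

**(b)** The three limits
$$\lim_{L\to\infty}\frac{-\log\delta_L}L,\qquad 
\lim_{L\to\infty}\frac{-1}L\log\frac{\operatorname{Tr}Pe^{-LH_L^+}}{\operatorname{Tr}e^{-LH_L^+}},\qquad
\lim_{L\to\infty}\bigl(\inf\operatorname{spec}H_L^--E_0(L)\bigr)$$
exist and are equal. They are the tunnelling rate, the surface tension and the kink mass. Their common value $M$ satisfies
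$$|M-\sigma/\hbar-\mu|\le\hbar^\gamma .$$

**Example.** For $W=\frac12(1-u^2)^2$ we have $m=2$, $\sigma=\frac43$ and
$$d(p^2)=\prod_{\kappa=1,2}\frac{\omega_p-\kappa}{\omega_p+\kappa}\,e^{2\kappa/\omega_p}.$$
Differentiating in $\kappa=m\sin\vartheta$ shows that each factor contributes $-\frac m\pi(\sin\vartheta-\vartheta\cos\vartheta)$ to $\mu$. Hence
$$M=\frac4{3\hbar}+\frac1{2\sqrt3}-\frac3\pi+O(\hbar^\gamma).$$

### Earlier work and what is new

The formula in (a) is the prediction of instanton calculus [Co, Mü]. It was tested numerically for $\phi^4_2$ in [RV, BL]. For finitely many degrees of freedom the rigorous theory is classical [Si2, HS]; see also the recent paper [Sh]. Brooks and Di Gesù [BD] obtain sharp asymptotics for an infinite-dimensional Witten Laplacian, whose ground state is explicit and which needs no Wick renormalisation.

For $P(\phi)_2$ Hamiltonians the best result I know is Aida's [Ai]. He proves that $\limsup\hbar\log(\text{gap})$ is at most minus the Agmon distance. He works on the line with a spatially cut-off interaction, remarks that the same bound holds on a finite interval, and states that the precise asymptotics of the gap is open. Part (a) settles this problem in the periodic box. It gives the matching lower bound and the prefactor, and it covers every $L\ge1$.

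In infinite volume, the existence of two massive phases is due to Glimm, Jaffe and Spencer [GJS]. Bellissard, Fröhlich and Gidas [BFG] bound the soliton mass below by a surface tension and obtain the order $\hbar^{-1}$. Stuart [St] derives the correction $\mu$ of [DHN] for a spatially cut-off interaction. Gess, Seong and Tsatsoulis [GST] give Laplace expansions on a fixed torus about the constant minima. To my knowledge, (b) is the first proof of the Dashen–Hasslacher–Neveu formula for $\phi^4_2$ with both cutoffs removed.

I do not treat Aida's inhomogeneous cutoff on the line. I also do not identify $M$ with the mass in the algebraic soliton sectors used in [BFG].

### Method

The starting point is the key idea of [St]. One uses the same regularisation and counterterms in the kink sector as in the vacuum sector, splits off the zero mode, and compares the two Gaussian measures. Here the kink is turned to run in Euclidean time, and the comparison evaluates $\operatorname{Tr}Pe^{-TH_L^+}$ (§3).

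That trace is an alternating sum in which the excited levels could swamp the exponentially small $\delta_L$. In §5 we show that they cancel in pairs, using an Agmon estimate that depends only logarithmically on the ultraviolet cutoff.

In §§6–7 we reach infinite volume by exchanging space and time. The doubling argument of §6 adapts the purity argument from the 2026 proof of the Haldane gap; see [H1, H2], the first of which also treats near degeneracy. We prove the version we need.

### Conventions

Put $\rho=\hbar^{-a}$, where $a>0$ is small and depends only on $W$. Constants $c,C$ depend only on $W$ and not on $a$, so a factor $\rho^C$ can be absorbed by any fixed positive power of $\hbar$. The threshold $\hbar_0$ and the constants in $O(\hbar^\infty)$ may depend on $a$.

## 2. Preliminaries

### The determinant

The operator $-\partial^2+m^2+v$ is nonnegative, with simple isolated eigenvalue $0$ and eigenfunction $k'$. So $d$ is analytic on $\operatorname{Re}\lambda>-m^2$, has a simple zero at $0$, and is positive on $(0,\infty)$. The Hilbert–Schmidt bound gives $\log d(\lambda)=O(|\lambda|^{-3/2})$ at infinity in the right half-plane. By Cauchy's estimate, $|(\log d)'(\lambda)|\le C/\lambda$ for $\lambda>0$.

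Apply Poisson summation to the smooth function $\log[d(p^2)(p^2+m^2)/p^2]$, and use
$$\prod_{p\ne0}\frac{p^2}{p^2+m^2}=\Bigl(\frac{mL/2}{\sinh (mL/2)}\Bigr)^2,\qquad \int_{\mathbb R}\log\frac{p^2+m^2}{p^2}\,dp=2\pi m.$$
This gives $D_L=L^2e^{2\mu L+O(1/L)}$. Thus, for $L\ge1$,
$$\delta_L^{\rm sc}=\sqrt{\frac{2\sigma}{\pi\hbar L}}\;e^{-LM_{\rm sc}+O(1/L)},\qquad M_{\rm sc}:=\frac\sigma\hbar+\mu.\tag{2}$$

### Traces

Put
$$Z(L,T)=\operatorname{Tr}e^{-TH_L^+},\qquad Z^{\rm a}(L,T)=\operatorname{Tr}Pe^{-TH_L^+},\qquad q=Z^{\rm a}/Z .$$
We use the standard construction of these Hamiltonians and the Feynman–Kac trace formula [Si1, HK]:
$$Z=Z_0\,\mathbb E e^{-V},\qquad Z^{\rm a}=Z_0^{\rm a}\,\mathbb Ee^{-V}.$$
The expectation is over the free field on the $L\times T$ torus $\Lambda$. The field is periodic in $x$, and is periodic in $t$ for $Z$ and antiperiodic in $t$ for $Z^{\rm a}$. The interaction is $V=\int_\Lambda:\!U(\phi)\!:$, Wick ordered with respect to the plane. The free factors are
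$$Z_0=e^{-Te^+(L)}\prod_p(1-e^{-T\omega_p})^{-1},\qquad Z_0^{\rm a}=e^{-Te^+(L)}\prod_p(1+e^{-T\omega_p})^{-1}.$$
The twisted formula, and the corresponding formula for $H^-$, have the same proof as the periodic one: use Mehler's formula at finite $N$ and pass to the limit by Nelson's estimate.

Let $\chi$ be the sign character of the period lattice determined by the boundary conditions. By Poisson summation, the logarithm of either free factor is
$$\frac{LT}{8\pi}\sum_{\mathbf n\ne0}\chi(\mathbf n)\int_0^\infty s^{-2}e^{-m^2s-|\mathbf n|^2/4s}\,ds .$$
Both this expression and $\mathbb Ee^{-V}$ treat the two directions alike. We obtain Nelson's symmetry:
$$Z(L,T)=Z(T,L),\qquad Z^{\rm a}(L,T)=\operatorname{Tr}e^{-LH_T^-}.\tag{3}$$
Since $Z^{\rm a}>0$ for all $T$, we have $\delta_L\ge0$.

### A polynomial cutoff suffices

Let $\Sigma$ be the Fourier projection onto either the strip $|p|\le N$ or the square $|p|,|p_0|\le N$, where $p_0$ is the frequency in $t$. Put $z_\Lambda=\frac1{2\pi}\sum_{\mathbf n\ne0}\chi(\mathbf n)K_0(m|\mathbf n|)$ and
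$$V_\Sigma=\int_\Lambda U_b(\Sigma\phi),\qquad\text{where }\ \bigl|b-\operatorname{Var}(\Sigma\phi(0))+z_\Lambda\bigr|\le1/N .$$
For the strip, the constant (1) is admissible when $T\ge1$ and $N$ is large, since the discrepancy is $O(e^{-N})$.

**Lemma 1.** There is $K\ge10$ such that, for $N=\hbar^{-K}$, $1\le L,T\le\hbar^{-2}$, either cutoff and either boundary condition,
$$\mathbb Ee^{-V}=(1+O(\hbar))\,\mathbb Ee^{-V_\Sigma}.$$

*Proof.* First let $N$ be any large number. Let $\mathcal C$ and $\mathcal C_\Sigma$ be the covariance kernels. By the Hausdorff–Young inequality they are bounded in $L^s(\Lambda)$ for each $2\le s<\infty$, uniformly in $L,T\ge1$, and $\|\mathcal C-\mathcal C_\Sigma\|_2\le C/N$.

For even $n$, the variance of $\int(:\!\phi^n\!:-:\!(\Sigma\phi)^n\!:)$, with torus Wick ordering, is $n!\,|\Lambda|\int(\mathcal C^n-\mathcal C_\Sigma^n)\le C|\Lambda|/N$. The nonconstant coefficients of $U$ are bounded, and so is $z_\Lambda$. Hence $\|V-V_\Sigma\|_{L^2}\le C|\Lambda|N^{-1/2}$, and hypercontractivity gives
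$$\mathbb P(|V-V_\Sigma|>s)\le C\exp\bigl(-c(s\hbar^4\sqrt N)^c\bigr).$$

Since $|b|\le C\log N$, we have pointwise $V_\Sigma\ge-C\hbar^{-5}(1+\hbar\log N)^C$. Taking $N=e^{j/\hbar}$ for $j=1,2,\dots$ gives
$$\mathbb P(V<-C\hbar^{-5}j^C)\le C\exp\bigl(-c(\hbar^4e^{j/2\hbar})^c\bigr).$$
Therefore $\mathbb Ee^{-2V}\le e^{C\hbar^{-5}}$.

Now choose $K$ so that $N=\hbar^{-K}$ gives $\mathbb P(|V-V_\Sigma|>\hbar)\le e^{-\hbar^{-6}}$. By Cauchy–Schwarz, this event contributes at most $e^{-\hbar^{-6}/3}$ to either expectation. That is negligible, because Jensen's inequality gives $\mathbb Ee^{-V_\Sigma}\ge e^{-C\hbar^{-5}}$. ∎

From now on $N=\hbar^{-K}$.

## 3. One instanton on a torus of moderate size

**Proposition 2.**

1. If $1\le L,T\le\rho^7$, then $Z=2Z_0(1+O(\hbar^{1/6}))$ and $q\le e^{-c/\hbar}$.
2. If $1\le L\le\rho$ and $T=\rho^7$, then $q=\frac12T\delta_L^{\rm sc}(1+O(\hbar^{1/6}))$.

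In this section $1\le L,T\le\rho^7$. We use the square cutoff with $b=\operatorname{Var}(\Sigma\phi(0))-z_\Lambda$. Let $X$ be the finite-dimensional real range of $\Sigma$, and put
$$A_0=(-\Delta+m^2)|_X,\qquad S(u)=\int_\Lambda\tfrac12|\nabla u|^2+W(u),\qquad I(B)=\mathbb E\bigl[e^{-V_\Sigma};\sqrt\hbar\,\Sigma\phi\in B\bigr].$$

We use two elementary facts about $X$. By Cauchy–Schwarz in Fourier space,
$$\|\zeta\|_\infty^2\le C\log N\,\langle\zeta,A_0\zeta\rangle\qquad(\zeta\in X).\tag{4}$$
By Bernstein's inequality and a union bound over a grid of mesh $c/N$, a centred Gaussian $\zeta\in X$ with pointwise variance at most $s^2$ satisfies
$$\mathbb P(\|\zeta\|_\infty>\lambda)\le CN^2|\Lambda|e^{-c\lambda^2/s^2}.\tag{5}$$

### Large fields

The next bound is in the spirit of the variational method of [BG].

**Lemma 3.** Let $\varepsilon=\rho\sqrt\hbar$ and $0\le s\le C|\Lambda|$. Let $B\subset X$ be a Borel set, and suppose $S(w)\ge s$ for every $w\in X$ with $\operatorname{dist}_\infty(w,B)\le\varepsilon$. Then
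$$I(B)\le\exp(-s/\hbar+\rho^C\hbar^{-1/2}).$$

*Proof.* We may assume $I(B)>0$. Let $\nu$ be the probability measure on $X$ with density $e^{-V_\Sigma}1_{\{\sqrt\hbar\phi\in B\}}/I(B)$ relative to the free measure. Then $-\log I(B)=\mathbb E_\nu V_\Sigma+\operatorname{Ent}(\nu)$, where $\operatorname{Ent}$ is the relative entropy.

Talagrand's Gaussian transport inequality [Ta] provides a coupling of $\phi\sim\nu$ with a free field $Y$ such that $\frac12\mathbb E\langle\phi-Y,A_0(\phi-Y)\rangle\le\operatorname{Ent}(\nu)$. Put $g=\sqrt\hbar\,Y$, $w=\sqrt\hbar(\phi-Y)$ and $Q(u)=W(u)-\frac12m^2u^2$. Then
$$-\hbar\log I(B)\ge\mathbb E\Bigl[\tfrac12\langle w,A_0w\rangle+\int Q_{\hbar b}(w+g)\Bigr].$$

The bracket is always at least $-C|\Lambda|$. By (5), $\|g\|_\infty\le\varepsilon$ with probability at least $1-\hbar$. On that event $S(w)\ge s$ and
$$Q_{\hbar b}(w+g)\ge Q(w)-C\varepsilon(1+W(w)),$$
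so the bracket is at least $(1-C\varepsilon)s-C\varepsilon|\Lambda|$. ∎

### Classical stability

Let $T=\rho^7$. Smoothly flatten the exponential tails of $k$ in $T/4\le|t|\le T/2$, extend antiperiodically, and apply $\Sigma$. This gives $u_0\in X$, independent of $x$, with $u_0-k=O(\hbar^\infty)$ in every $C^j[-T/2,T/2]$.

Put $u_s=u_0(\cdot-s)$ for $s\in\mathbb R/2T\mathbb Z$. For antiperiodic $f\in H^1_{\rm loc}(\mathbb R)$ put $\mathcal E(f)=\int_0^T\frac12f'^2+W(f)$.

**Lemma 4.** We have $\mathcal E(f)\ge\sigma-\hbar$. If $\mathcal E(f)\le\sigma+\alpha$ with $\hbar\le\alpha\le\hbar^{1/4}$, then $\|f-u_s\|_\infty\le C\sqrt\alpha$ for some $s$.

*Proof.* After a translation, $f(0)=f(T)=0$ and $f$ takes the value $\xi=\max|f|$ in $[0,T]$. If $\xi\ge1$, then $f$ takes the value $1$, and $\mathcal E(f)\ge2\int_0^1\sqrt{2W}=\sigma$.

If $\xi<1$, let $\lambda=\min_{[0,\xi]}W$, which is comparable to $(1-\xi)^2$. Then
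$$\mathcal E(f)\ge\lambda T+2\int_0^\xi\sqrt{2(W-\lambda)}\ge\sigma+\lambda\,(T-C-C|\log\lambda|).$$
The right side is at least $\sigma+\lambda$ if $\lambda\ge\hbar^2$, and at least $\sigma-\hbar$ otherwise. This proves the first claim. Under the hypothesis of the second, it also gives a point $t_1$ with $|f(t_1)-1|\le C\sqrt\alpha$.

Extend $f|_{[t_1-T,t_1]}$ to the line by interpolating linearly to $\mp1$ over unit intervals. The extension has energy at most $\sigma+C\alpha$. Truncate it to $[-1,1]$ and call the result $F$. The truncation moves it by at most $C\sqrt\alpha$, because $F$ has energy at least $\sigma$ and an overshoot of height $h$ costs at least $ch^2$.

Choose $s\in[t_1-T,t_1]$ with $F(s)=0$. By Bogomolny's identity, $g=F'-\sqrt{2W(F)}$ satisfies $\|g\|_2^2\le C\alpha$. The difference $\zeta=F-k(\cdot-s)$ solves
$$\zeta'=\beta\zeta+g,\qquad\zeta(s)=0,$$
where $\beta$ is a difference quotient of $\sqrt{2W}$ on $[-1,1]$. Thus $|\beta|\le C$, and $\pm\beta\le-m/2$ whenever $\pm(t-s)\ge C$ and $|\zeta|\le c$. Gronwall's inequality and continuity give $\|\zeta\|_\infty\le C\sqrt\alpha$.

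In particular $k(\cdot-s)$ is within $C\sqrt\alpha$ of $\mp1$ at the ends of $[t_1-T,t_1]$. Since $k$ is monotone, $k(\cdot-s)$ differs from $u_s$ by at most $C\sqrt\alpha$ on that interval. ∎

We now treat two cases together.

- **(P)** Periodic fields, with $1\le L,T\le\rho^7$. Put $\mathcal M=\{\pm1\}$ and $S_0=0$.
- **(A)** Antiperiodic fields, with $1\le L\le\rho$ and $T=\rho^7$. Put $\mathcal M=\{u_s\}$ and $S_0=\sigma L$.

**Lemma 5.** Let $\alpha=\hbar^{0.45}$. If $w\in X$ and $S(w)\le S_0+\alpha$, then $\operatorname{dist}_\infty(w,\mathcal M)\le\rho^C\sqrt\alpha$.

*Proof.* We first find $u_*\in\mathcal M$ such that $\zeta=w-u_*$ satisfies $\|\zeta\|_2\le\rho^C\sqrt\alpha$.

In case (P) this follows from Poincaré's inequality and $W(u)\ge c(|u|-1)^2$. In case (A), some $x_0$ has $\mathcal E(w(\cdot,x_0))\le\sigma+\alpha$, and Lemma 4 supplies $u_*$ close to $w(\cdot,x_0)$. The lower bound in Lemma 4 gives $\frac12\|\partial_xw\|_2^2\le\alpha+L\hbar$, so we can integrate in $x$.

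In both cases $u_*$ is critical for $S$ up to $O(\hbar^\infty)$, and $W''\ge-C$. Hence
$$\alpha\ge\tfrac12\|\nabla\zeta\|_2^2-C\|\zeta\|_2^2-O(\hbar^\infty).$$
Now apply (4). ∎

### Proof of Proposition 2

Lemmas 3 and 5 give
$$I\bigl(\operatorname{dist}_\infty(\cdot,\mathcal M)>\hbar^{0.21}\bigr)\le\exp(-S_0/\hbar-\hbar^{-1/2}).\tag{6}$$
This is negligible, since the main terms below exceed $e^{-S_0/\hbar-C\rho}$.

Put $\eta=\hbar^{1/5}$. Let $u=u_*+\zeta$ with $u_*\in\mathcal M$ and $\|\zeta\|_\infty\le\eta$. Put $v_*=W''(u_*)-m^2$ and $A=A_0+\Sigma v_*\Sigma$. Taylor's formula gives
$$\tfrac12\langle u,A_0u\rangle+\hbar V_\Sigma=S_0+\tfrac12\langle\zeta,A\zeta\rangle-\tfrac{\hbar b}2\int_\Lambda v_*+O\bigl(\eta\|\zeta\|_2^2+\hbar\eta\rho^C\bigr).\tag{7}$$

**Part 1.** In case (P) we have $A=A_0$. By (7), the integral near each of $\pm1$ lies, up to a factor $1+O(\eta\rho^C)$, between two Gaussian integrals with forms $A_0\pm C\eta$, restricted to $\|\zeta\|_\infty\le\eta$.

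By (4) and (5), the restriction changes these integrals by a factor $1+O(\hbar)$. The terms $\pm C\eta$ change them by a factor $1+O(\eta\operatorname{Tr}A_0^{-1})=1+O(\eta\rho^C)$. Thus $I(X)=2(1+O(\hbar^{1/6}))$, and Lemma 1 gives the formula for $Z$.

An antiperiodic function of $t$ has a zero. It either stays in $[-\frac12,\frac12]$ or passes from $0$ to $\pm\frac12$. So $S\ge c$ on all antiperiodic fields when $L,T\ge1$. Lemma 3 with $B=X$, together with $Z_0^{\rm a}\le Z_0$, gives $q\le e^{-c/\hbar}$.

**Part 2, step 1: the Hessian.** Take $u_*=u_0$. Let $X^\perp=X\cap(u_0')^\perp$, and let $A_\perp$ be the compression of $A$ to $X^\perp$.

Consider $h_T=-\partial_t^2+W''(u_0)$ on antiperiodic functions. Localise by the IMS formula to $|t|\le T/4$ and to $T/8\le|t|\le T/2$. On the first region use the spectral gap on the line, and on the second use $W''(u_0)\ge m^2/2$. This gives $h_T\ge c$ on $(u_0')^\perp$.

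Since $h_Tu_0'=O(\hbar^\infty)$, we also have $h_T\ge-O(\hbar^\infty)$ on all antiperiodic functions. Decomposing in spatial momentum gives $A_\perp\ge cL^{-2}$. As $A\ge A_0-C$, we obtain, using (4) for the trace,
$$A_\perp\ge\rho^{-C}A_0\ \text{ as forms on }X^\perp,\qquad\operatorname{Tr}A_\perp^{-1}\le\rho^C.\tag{8}$$

**Step 2: the collective coordinate.** Consider the map
$$(s,\zeta)\mapsto(u_0+\zeta)(t-s,x),\qquad s\in\mathbb R/2T\mathbb Z,\quad\zeta\in X^\perp,\quad\|\zeta\|_\infty\le\eta .$$
Its Jacobian is $\bigl|\|u_0'\|_2^2-\langle\zeta,u_0''\rangle\bigr|/\|u_0'\|_2=\sqrt{\sigma L}\,(1+O(\eta\rho^C))$.

Note that $\|u_s-u_{s'}\|_2\ge c\min(1,|s-s'|)$, with the distance taken modulo $2T$. Suppose $\operatorname{dist}_\infty(u,\mathcal M)\le\hbar^{0.21}$, and choose $s$ minimising $\|u-u_s\|_2$. Then $u-u_s\perp u_s'$ and $\|u-u_s\|_\infty\le\rho^C\hbar^{0.21}\le\eta$. So the image contains the complement of the set in (6).

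The map is also injective. Two preimages of $u$ have $|s-s'|\le\eta\rho^C$, and both are zeros of $s\mapsto\langle u,u_s'\rangle$. Between them this function has derivative $\sigma L+O(\eta\rho^C)>0$.

By (7) and (8), the Gaussian comparison of Part 1 now applies on $X^\perp$. It gives
$$I(X)=2T\sqrt{\frac{\sigma L}{2\pi\hbar\,\mathcal D}}\;e^{-\sigma L/\hbar}\,(1+O(\eta\rho^C)),\qquad
\mathcal D=\frac{\det A_\perp}{\det A_0}\,e^{-b\int_\Lambda v_*}.\tag{9}$$

**Step 3: the determinant.** Since $Au_0'=O(\hbar^\infty)$, the Schur complement formula and (8) give
$$\det(A+\hbar)=\hbar\,\det A_\perp\,(1+O(\hbar\rho^C)).$$
The vacuum counterterm is
$$b\int_\Lambda v_*=\operatorname{Tr}(\Sigma v_*\Sigma A_0^{-1})-z_\Lambda\int_\Lambda v_* ,$$
which is exactly what turns the determinant into a Carleman determinant. Also $z_\Lambda=z_L^++O(\hbar^\infty)$. Replacing $A_0$ by $A_0+\hbar$ and factorising over spatial momenta, we get
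$$\mathcal D=(1+O(\hbar\rho^C))\;e^{Lz_L^+\int v}\;\hbar^{-1}\prod_{|p|\le N}d_{T,N}(p^2+\hbar).$$
Here $d_{T,N}(\lambda)=\det_2(1+\Sigma R^{1/2}v_*R^{1/2}\Sigma)$, and $R=(-\partial_t^2+m^2+\lambda)^{-1}$ acts on antiperiodic functions of $t$.

We have $\|R^{1/2}v_*R^{1/2}\|_{\rm HS}^2\le C(1+\lambda)^{-3/2}$. So the factors with $|p|>1/\hbar$ have product $1+O(L\hbar^2)$, both for $d_{T,N}$ and for $d$.

For the remaining factors, recall that $\det_2$ is Lipschitz on Hilbert–Schmidt bounded sets [Si3]. Removing $\Sigma$ costs at most $CN^{-1}\|v_*R^{1/2}\|_{\rm HS}\le C/N$.

Next rewrite the determinant using the kernel $\operatorname{sgn}(v_*)|v_*|^{1/2}R\,|v_*|^{1/2}$ on $[-T/2,T/2]^2$. By the method of images, $R(t,t')$ differs from the kernel on the line by $O(e^{-m(T-|t-t'|)})$. Since $|v(t)|\le Ce^{-m|t|}$, passing to the line costs $O(\hbar^\infty)$.

Thus $d_{T,N}=d+O(\hbar^4)$ uniformly for $\lambda\ge0$. There are at most $\rho/\hbar$ remaining factors, and $d(p^2+\hbar)\ge c\hbar$, so we may replace $d_{T,N}$ by $d$. Finally, $d(\hbar)/\hbar=d'(0)+O(\hbar)$ and $|(\log d)'|\le C/\lambda$. Hence
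$$\mathcal D=D_L(1+O(\hbar\rho^C)).$$

So (9) reads $I(X)=T\delta_L^{\rm sc}(1+O(\hbar^{1/6}))$. Since $Z_0^{\rm a}/Z_0=1+O(\hbar^\infty)$, Lemma 1 and Part 1 finish the proof. ∎

## 4. Recognising a doublet from traces

This section applies to any operator that commutes with $P$ and has finite traces with $Z^{\rm a}(T)>0$ for all $T>0$. We suppress $L$.

Let $r(T)=\sum e^{-T(E-E_0)}$, where the sum omits one lowest eigenvalue of each parity. Put
$$\theta(T)=T\delta+r(T),\qquad y(T)=\log\frac{Z(T)^2}{2Z(2T)}.$$
Then $r(T')\le r(T)^{T'/T}$ for $T'\ge T$, and
$$Ze^{TE_0}=1+e^{-T\delta}+r,\qquad Z^{\rm a}e^{TE_0}=1-e^{-T\delta}+O(r),\qquad q=\tanh(T\delta/2)+O(r).\tag{10}$$

**Lemma 6.** If either $\theta(T)$ or $|y(T)|+q(T)$ is below a small absolute constant, then they are comparable up to absolute constants. In that case $\theta(2T)\le2\theta(T)$ and $|y(2T)|\le C\theta(T)^2$.

*Proof.* If $\theta$ is small, (10) gives $q=O(\theta)$ and $y=O(r+\theta^2)$. Together with $r(2T)\le r(T)^2$, this also gives the last two claims.

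Conversely, let $\pi_\pm$ be the largest Gibbs probabilities in the two parity sectors. Each sector has total probability at most $(1+q)/2$. The sum of the squares of all the probabilities is $\frac12e^{-y}$. Hence
$$\tfrac12e^{-y}\le\tfrac12(1+q)(\pi_++\pi_-),\qquad\pi_\pm\le\tfrac12(1+q).$$
It follows that $\pi_\pm=\frac12+O(|y|+q)$. Now use $e^{-T\delta}=\pi_-/\pi_+$ and $r=(1-\pi_+-\pi_-)/\pi_+$. ∎

Proposition 2(1) and the formula for $Z_0$ give
$$|y(L,T)|+q(L,T)\le C(Le^{-cT}+\hbar^{1/6})\qquad(1\le L,T\le\rho^7/2).\tag{11}$$

## 5. From the twisted trace to the splitting

**Proposition 7.** For $1\le L\le\rho$ we have $\delta_L=\delta_L^{\rm sc}(1+O(\hbar^{1/6}))$.

*Proof.* **Step 1: a finite-dimensional operator.** Let $X_1$ be the space of real trigonometric polynomials in $x$ with $|p|\le N$, with the $L^2(0,L)$ metric. With $b$ as in (1), define on $L^2(X_1)$
$$\tilde H=-\tfrac12\Delta_{X_1}+\int_0^L\bigl[\tfrac12\phi_x^2+\tfrac12m^2\phi^2+U_b(\phi)\bigr]dx-\tfrac12\sum_{|p|\le N}\omega_p+e^+(L).$$
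Tildes mark the quantities of §4 for $\tilde H$. The omitted free modes contribute a factor $1+O(\hbar^\infty)$ to the traces. So Lemma 1, with the strip cutoff, gives
$$\tilde Z=Z(1+O(\hbar)),\qquad\tilde Z^{\rm a}=Z^{\rm a}(1+O(\hbar))\qquad(1\le T\le\hbar^{-2}).\tag{12}$$

By (11), (12) and Lemma 6, both $\theta(\rho)$ and $\tilde\theta(\rho)$ are at most $1/e$. Therefore
$$r(T),\ \tilde r(T)\le e^{-T/\rho}\qquad(T\ge\rho).\tag{13}$$
Also $\tilde E_0\le1$, because $1\le\tilde Z(\rho)\le3e^{-\rho\tilde E_0}$. Put $\hat H=\tilde H-\tilde E_0$.

**Step 2: a form bound.** Let $u=\sqrt\hbar\,\phi$, let $\bar u$ be its spatial mean, and put
$$\mathcal Q=\hbar^{-1}\min\Bigl\{\int_0^LW(u)\,dx+\frac{\|u-\bar u\|_2^2}{2L^2},\ \ L\max_{[-1,1]}W\Bigr\}.$$
For the real coordinate $\xi$ of a mode with $p\neq0$,
$$-\tfrac12\partial_\xi^2+\tfrac12p^2\xi^2\ge\tfrac12L^{-2}\xi^2+\tfrac12\sqrt{p^2-L^{-2}} .$$
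These zero-point energies nearly cancel the subtraction in $\tilde H$:
$$\sum_{0<|p|\le N}\bigl(\omega_p-\sqrt{p^2-L^{-2}}\bigr)\le CL\log N.$$
Moreover $\frac12m^2\phi^2+U_b(\phi)=\hbar^{-1}W_{\hbar b}(u)+\frac12m^2b$, and $W_{\hbar b}\ge W-C\hbar\log N\,(1+W)$. Since $\hbar\mathcal Q\le CL$, we obtain, as quadratic forms,
$$\hat H\ge(1-C\hbar\log N)\mathcal Q-CL\log N\ge\mathcal Q-\rho^2.\tag{14}$$

**Step 3: an Agmon estimate.** Put
$$\Phi(u)=\int_0^u\sqrt{2W}\,1_{[-1,1]},\qquad G=\hbar^{-1}\int_0^L\Phi(u)\,dx,\qquad\mathcal A=\frac{\sigma L}{2\hbar}-|G| .$$
Then $G$ is odd, and, with the gradient taken in $\phi$,
$$\tfrac12|\nabla G|^2\le\mathcal Q,\qquad0\le\mathcal A\le C_1L^2\mathcal Q.\tag{15}$$
The first inequality holds because $\nabla G$ is the projection of $\hbar^{-1/2}\Phi'(u)$ onto $X_1$. For the second, use $\hbar\mathcal A\le\sigma L/2$ and
$$\hbar\mathcal A\le C\min_\pm\|u\mp1\|_2^2\le C\Bigl(\int W(u)\,dx+\|u-\bar u\|_2^2\Bigr).$$

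Let $\hat H\psi=E\psi$ with $\psi$ real and normalised. Put $\beta=E+\rho^2$ and $R=2C_1L^2\beta$. Following [HS], take the bounded Lipschitz weight $w=F(\mathcal A)$, where $F(0)=0$ and $F'(s)=(1-R/s)_+$. Agmon's identity and (14) give
$$\int\bigl(\mathcal Q-\tfrac12|\nabla w|^2-\beta\bigr)e^{2w}\psi^2\le0 .$$

Where $\mathcal A\le R$ we have $w=0$. Where $\mathcal A>R$, (15) gives $\mathcal Q-\frac12|\nabla w|^2\ge\mathcal QR/\mathcal A\ge2\beta$. Hence $\int e^{2w}\psi^2\le2$.

On the barrier $\mathcal B=\{|G|\le1\}$ we have $w\ge\sigma L/2\hbar-CR\log(1/\hbar)$. Therefore
$$\|1_{\mathcal B}\psi\|^2\le\exp\bigl(-\sigma L/\hbar+\rho^5(1+E)\bigr).\tag{16}$$

**Step 4: pairing the excited levels.** Let $E_j^\pm$, $j\ge0$, be the even and odd eigenvalues of $\hat H$ in increasing order. Fix $j\ge1$ and let $E=\min(E_j^+,E_j^-)$. By (13), $E\ge1/\rho$ and $j+1\le3e^{\rho E}$.

Let $\mathcal S$ be the real span of the first $j+1$ eigenfunctions in a sector attaining this minimum. By (16), every $\psi\in\mathcal S$ satisfies
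$$\|1_{\mathcal B}\psi\|^2\le\kappa\|\psi\|^2,\qquad\kappa:=\exp(-\sigma L/\hbar+3\rho^6E).$$

Multiplication by $f=\max(-1,\min(1,G))$ reverses parity. For normalised $\psi\in\mathcal S$ we have $\|f\psi\|^2\ge1-\kappa$ and
$$\langle f\psi,(\hat H-E)f\psi\rangle=\langle\psi,(\hat H-E)\psi\rangle-\langle(1-f^2)\psi,(\hat H-E)\psi\rangle+\tfrac12\|\psi\nabla f\|^2 .$$
The first term is nonpositive. The second is at most $\kappa E$, because $1-f^2$ is supported in $\mathcal B$ and $(\hat H-E)\psi$ is an element of $\mathcal S$ of norm at most $E$. The third is at most $C\kappa L/\hbar$, by (15).

If $\kappa\le\frac12$, the min–max principle now gives $|E_j^+-E_j^-|\le2\kappa(E+CL/\hbar)$. Thus, for $T=\rho^7$,
$$|e^{-TE_j^+}-e^{-TE_j^-}|\le2T\kappa\,(E+CL/\hbar)\,e^{-TE}\le e^{-\sigma L/\hbar}e^{-TE/2}.$$
The first inequality is trivial if $\kappa>\frac12$, so this holds for every $j\ge1$. Summing over $j$ and using (13),
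$$\operatorname{Tr}Pe^{-T\hat H}=1-e^{-T\tilde\delta}+O\bigl(e^{-\sigma L/\hbar-\rho^6/2}\bigr).$$
By (2), the error is $O(\hbar^\infty)\delta_L^{\rm sc}$. Proposition 2(2), together with (10), (12) and (13), therefore gives $\tilde\delta=\delta_L^{\rm sc}(1+O(\hbar^{1/6}))$.

**Step 5: removing the cutoff.** Take $T=\hbar^{-2}$. By (13), both $r(T)$ and $\tilde r(T)$ are now $O(\hbar^\infty)\delta_L^{\rm sc}$. So (10) and (12) give
$$\tanh(T\delta_L/2)=(1+O(\hbar))\tanh(T\tilde\delta/2).$$
Since $T\tilde\delta\to0$, this means $\delta_L=\tilde\delta(1+O(\hbar))$. ∎

## 6. The doublet persists on every circle

**Proposition 8.** There is $n_0$, depending only on $W$, such that for small $\hbar$ and $n_0\le L\le T$,
$$\delta_L\le e^{-cL},\qquad r(L,T)\le e^{-cT},\qquad|LE_0(T)-TE_0(L)|\le CTe^{-cL}.$$
Moreover, the gap assertion in Theorem (a) holds for all $L\ge1$.

*Proof.* The symmetry (3) has two consequences:
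$$y(2L,T)+2y(T,L)=2y(L,T)+y(2T,L),\tag{17}$$
$$q(2L,T)\le2e^{y(T,L)}q(L,T)^2.\tag{18}$$
Indeed, both sides of (17) equal $\log[Z(L,T)^4/(8Z(2L,2T))]$. Inequality (18) follows from $\operatorname{Tr}e^{-2LH_T^-}\le(\operatorname{Tr}e^{-LH_T^-})^2$.

Put $\Theta(n)=\max\{\theta(n,n),\theta(2n,n)\}$, and suppose that $\Theta=\Theta(n)$ is small. We apply Lemma 6 repeatedly.

1. Doubling the time gives $\theta(n,2n)\le2\Theta$, and shows that $y(n,2n)$ and $y(2n,2n)$ are $O(\Theta^2)$.
2. By (18), $q(2n,2n)=O(\Theta^2)$. Hence $\theta(2n,2n)=O(\Theta^2)$.
3. By (17) and (18) at $(L,T)=(2n,n)$, both $y(4n,n)$ and $q(4n,n)$ are $O(\Theta)$. Hence $\theta(4n,n)=O(\Theta)$, and so $y(4n,2n)=O(\Theta^2)$.
4. By (18), $q(4n,2n)=O(\Theta^4)$. Hence $\theta(4n,2n)=O(\Theta^2)$.

So there is an absolute constant $C_*\ge1$ such that $\Theta(n)\le1/C_*$ implies $\Theta(2n)\le C_*\Theta(n)^2$.

By (11), we can choose $n_0$ large and then $\hbar$ small so that $\Theta(n)\le1/(eC_*)$ on $[n_0,2n_0]$, and $\theta(L,n_0)\le1/e$ for $1\le L\le n_0$. Iteration gives $\Theta(L)\le e^{-L/(2n_0)}$ for all $L\ge n_0$. The first two bounds follow, and so does the gap for every $L\ge1$.

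Let $\bar e(L)=E_0(L)/L$. Applying (10) to both sides of $Z(L,2L)=Z(2L,L)$ gives
$$|\bar e(2L)-\bar e(L)|\le Ce^{-cL}/L^2.$$
For $T\ge L\ge n_0$ we also have
$$e^{-LT\bar e(T)}\le Z(T,L)=Z(L,T)\le3e^{-LT\bar e(L)} .$$
So $\liminf_{T\to\infty}\bar e(T)\ge\bar e(L)$ for every $L\ge n_0$, and $\bar e$ has a limit. The dyadic estimate shows that this limit is finite and within $Ce^{-cL}/L^2$ of $\bar e(L)$. This gives the third bound. ∎

## 7. Proof of the theorem

Propositions 7 and 8 give (a) for $L\le\rho$, and the gap for all $L$. Put
$$\tau(L)=-\frac{\log\delta_L}L,\qquad M(T)=\inf\operatorname{spec}H_T^--E_0(T),\qquad\mathcal N_T(L)=\operatorname{Tr}e^{-L(H_T^--E_0(T))}.$$
By the spectral theorem,
$$e^{-LM(T)}\le\mathcal N_T(L)\le e^{-(L-L')M(T)}\mathcal N_T(L')\qquad(L\ge L'>0).\tag{19}$$
By (3), (10) and Proposition 8, for $n_0\le L\le T$,
$$\mathcal N_T(L)=e^{O(Te^{-cL})}\bigl(1-e^{-T\delta_L}+O(e^{-cT})\bigr).$$

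Let $T\ge T_0:=e^{\sqrt\rho}$ and $\ell=(\log T)^2$. For $\ell/2\le L\le T$, the quantity $Te^{-cL}$ tends to zero uniformly as $\hbar\to0$. So in this range
$$\mathcal N_T(L)=(1+o(1))\,T\delta_L+O(e^{-cT}),\qquad\mathcal N_T(L)\le1.\tag{20}$$
In particular $M(T)\ge0$.

**The first scale.** Take $T=T_0$, so that $\ell=\rho$. Proposition 7, (2) and (20) give
$$\log\mathcal N_{T_0}(L)=-LM_{\rm sc}+O(\sqrt\rho)\qquad\text{for }L=\rho/2\text{ and }L=\rho .$$
The two inequalities in (19), with $L=\rho$ and $L'=\rho/2$, then give $M(T_0)=M_{\rm sc}+O(\rho^{-1/2})$.

Using (19) again, now with $L'=\rho$, we get $\log\mathcal N_{T_0}(L)=-LM_{\rm sc}+O(L\rho^{-1/2})$ for all $L\ge\rho$. For $L\le\sqrt{T_0}$ this makes the additive error in (20) negligible. Thus
$$\tau(L)=M_{\rm sc}+O(\rho^{-1/2})\qquad(\rho\le L\le\sqrt{T_0}).\tag{21}$$

**The inductive step.** Let $T\ge T_0$ and $J_T=[T^{1/4},T^{1/2}]$. We claim that if $\tau(L_*)\le2\sigma/\hbar$ for one $L_*\in J_T$, then
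$$|\tau(L)-M(T)|\le T^{-1/5}\qquad\text{for all }L\in J_T.\tag{22}$$

For small $\hbar$ we have $\hbar^{-1}\le T^{1/100}$. So $e^{-cT}$ is negligible compared with $e^{-3\sigma L/\hbar}$ for $L\in J_T$. By (19) and (20),
$$e^{-2\sigma L_*/\hbar}\le\mathcal N_T(L_*)\le e^{-(L_*-\ell)M(T)} ,$$
and hence $M(T)\le3\sigma/\hbar$. For any $L\in J_T$, (19) now gives
$$e^{-LM(T)}\le\mathcal N_T(L)\le e^{-LM(T)+3\sigma\ell/\hbar}.$$
The additive error in (20) is again negligible. Therefore
$$|\tau(L)-M(T)|\le T^{-1/4}\bigl(3\sigma\ell/\hbar+\log2T\bigr)\le T^{-1/5},$$
which proves the claim.

**Conclusion.** Put $T_j=T_0^{2^j}$ and $L_j=\sqrt{T_j}$. Then $L_j\in J_T$ for all $T\in[T_j,T_{j+1}]$, and $J_{T_{j+1}}=[L_j,L_{j+1}]$. So whenever $\tau(L_j)\le2\sigma/\hbar$, (22) gives
$$|M(T)-\tau(L_j)|\le T_j^{-1/5}\quad\text{on }[T_j,T_{j+1}],\qquad|\tau(L)-\tau(L_j)|\le2T_j^{-1/5}\quad\text{on }[L_j,L_{j+1}].$$

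We have $\sum_jT_j^{-1/5}=O(\hbar^\infty)$. Starting from (21), induction shows that $\tau(L_j)\le2\sigma/\hbar$ for every $j$. Thus $\tau(L)$ and $M(T)$ converge to the same limit $M$, and (21) extends to all $L\ge\rho$. In particular $M=M_{\rm sc}+O(\rho^{-1/2})$.

By (2), we also have $-L^{-1}\log\delta_L^{\rm sc}=M_{\rm sc}+O(\rho^{-1/2})$ for $L\ge\rho$. This completes (a), with $\gamma=a/3$.

It remains to identify the surface tension. By (10) and Proposition 8, $q(T,T)$ lies between $\frac13\mathcal N_T(T)$ and $\mathcal N_T(T)$. By (19) and (20),
$$e^{-TM(T)}\le\mathcal N_T(T)\le e^{-(T-\ell)M(T)} .$$
Since $\ell/T\to0$, we get $-T^{-1}\log q(T,T)\to M$. This proves (b). ∎

## References

- [Ai] S. Aida, *Tunneling for spatially cut-off $P(\phi)_2$-Hamiltonians*, J. Funct. Anal. 263 (2012); arXiv:1104.0486.
- [BD] M. Brooks, G. Di Gesù, *Sharp tunneling estimates for a double-well model in infinite dimension*, arXiv:1911.03187.
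- [BFG] J. Bellissard, J. Fröhlich, B. Gidas, *Soliton mass and surface tension in the $(\lambda|\phi|^4)_2$ quantum field model*, Comm. Math. Phys. 60 (1978), 37–72.
- [BG] N. Barashkov, M. Gubinelli, *A variational method for $\Phi^4_3$*, Duke Math. J. 169 (2020).
- [BL] Z. Bajnok, M. Lájer, *Truncated Hilbert space approach to the 2d $\phi^4$ theory*, arXiv:1512.06901.
- [Co] S. Coleman, *Aspects of Symmetry*, Cambridge University Press, 1985.
- [DHN] R. Dashen, B. Hasslacher, A. Neveu, *Nonperturbative methods and extended-hadron models in field theory II*, Phys. Rev. D 10 (1974), 4130.
- [GJS] J. Glimm, A. Jaffe, T. Spencer, *A convergent expansion about mean field theory I, II*, Ann. Phys. 101 (1976).
- [GST] B. Gess, K. Seong, P. Tsatsoulis, *Low temperature expansion for the Euclidean $\Phi^4_2$-measure*, arXiv:2404.14539.
- [H1] *Extensions of the Haldane gap proof: higher dimensions, near degeneracy, fermions and tensor-network states*, arXiv:2611.07400.
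- [H2] *Bridging gaps with tensor networks: from the Haldane gap and beyond*, arXiv:2611.11049.
- [HK] R. Høegh-Krohn, *Relativistic quantum statistical mechanics in two-dimensional space-time*, Comm. Math. Phys. 38 (1974).
- [HS] B. Helffer, J. Sjöstrand, *Multiple wells in the semi-classical limit I*, Comm. PDE 9 (1984).
- [Mü] G. Münster, *Tunneling amplitude and surface tension in $\phi^4$-theory*, Nucl. Phys. B 324 (1989).
- [RV] S. Rychkov, L. Vitale, *Hamiltonian truncation study of the $\phi^4$ theory in two dimensions II*, arXiv:1512.00493.
- [Sh] J. Shapiro, *Instantons in a double-well are Poisson distributed*, arXiv:2608.23342.
- [Si1] B. Simon, *The $P(\phi)_2$ Euclidean (Quantum) Field Theory*, Princeton University Press, 1974.
- [Si2] B. Simon, *Semiclassical analysis of low lying eigenvalues II. Tunneling*, Ann. of Math. 120 (1984).
- [Si3] B. Simon, *Trace Ideals and Their Applications*, 2nd ed., AMS, 2005, Chapter 9.
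- [St] D. Stuart, *Hamiltonian quantization of solitons in the $\phi^4_{1+1}$ quantum field theory*, arXiv:1904.02588.
- [Ta] M. Talagrand, *Transportation cost for Gaussian and other product measures*, Geom. Funct. Anal. 6 (1996).
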